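\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{qtn}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\conj}{\overline}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spc}{sp}
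\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}

\title{Unlikely intersections in arithmetic ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the Zilber--Pink conjecture for every arithmetic quotient of the complex ball, compact or not, and for subvarieties of every dimension. The proof bounds the heights of the isolated points at which a subvariety meets the special subvarieties. The bound comes from replacing a hermitian lattice by its determinant, as one does when counting cusps of Picard modular surfaces.
\end{abstract}


\section{Introduction}\label{intro}

An arithmetic quotient $X$ of the complex $n$-ball has countably many special subvarieties, namely its CM points and its totally geodesic subvarieties of positive dimension. A subvariety $Y$ should meet one of codimension greater than $\dim Y$ only by accident. The conjecture of Zilber \cite{Zilber} and Pink \cite{Pink} makes this expectation precise for any Shimura variety. Here we prove it for $X$.

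We use the formulation of Habegger--Pila \cite{HP16}. Subvarieties are closed, irreducible, and defined over $\C$ unless we say otherwise. Write $\spc(Y)$ for the smallest special subvariety containing $Y$, and $\dfc(Y) = \dim \spc(Y) - \dim Y$ for the \emph{defect}. We call $Y$ \emph{Hodge generic} if $\spc(Y) = X$. A subvariety $V \subseteq Y$ is \emph{optimal} if every strictly larger subvariety of $Y$ has strictly larger defect.

\begin{thm}\label{intro ZP}
Let $\Gam < \PU(n,1)$ be an arithmetic lattice and $X$ the associated ball quotient. Every subvariety $Y$ of $X$ has only finitely many optimal subvarieties. In particular, if $Y$ is Hodge generic, then the points of $Y$ that lie on special subvarieties of codimension greater than $\dim Y$ are not Zariski dense in $Y$.
\end{thm}

For hypersurfaces, and hence for $n \leq 2$, this is the Andr\'e--Oort conjecture, which is known \cite{Tsimerman, PST}. In higher codimension, Daw and Ren \cite{DR} reduced the conjecture for a general Shimura variety to the Ax--Schanuel theorem, since proved in \cite{MPT}, and to arithmetic conjectures, chiefly a lower bound for Galois orbits. That bound has been obtained mainly for curves, for instance asymmetric curves in products of modular curves \cite{HP12} and curves in $\mc{A}_g$ with multiplicative degeneration \cite{DO2}. See \cite{Daw} for a survey. Recent preprints treat subvarieties of abelian varieties \cite{OA1}, all curves in $Y(1)^3$ \cite{Papas}, and points with a CM factor on curves in $\mc{A}_2$ \cite{OA2}. The last of these is the closest in spirit to our result, though we use none of them. Picard modular varieties exist in every dimension and contain special subvarieties of every smaller dimension. We know of no other such family of Shimura varieties for which the full conjecture has been proved.

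After $\S$\ref{prelims} collects our tools, $\S$\ref{arithmetic} describes a family of abelian varieties $A_x$ over a finite cover of $X$, which we rename $X$. The heart of the paper is $\S$\ref{heights}, where we prove the following. A more complete statement is Theorem \ref{main bound}.

\begin{thm}\label{intro height}
Let $Y \subseteq X$ be defined over $\Qb$ and let $\ep > 0$. There is a constant $C$ such that if $x$ is an isolated point of $Y \cap S$, for any special subvariety $S$, then the Faltings height of $A_x$ is at most $C\,[\Q(x):\Q]^\ep$.
\end{thm}

One step of our proof resembles the way Zink \cite{Zink} and Stover \cite{Stover} count cusps. They reduce a hermitian lattice to its determinant, which is an ideal class, and Stover then uses Siegel's theorem to control infinitely many fields at once. We apply a similar reduction to the lattices into which a special subvariety splits the homology of $A_x$. The ideal class picks out a CM abelian variety with the same determinant. Keeping track of metrics, we find that a certain subspace of $\Lie(A_x)$, representing the normal space to $\spc(x)$, has height controlled by a CM height. That height is small by the averaged Colmez formula and the Brauer--Siegel theorem. On the other hand, a curvature computation shows that at an isolated intersection the height of the normal space dominates the height of $x$.

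Several ideas are borrowed. The use of a semipositive form that degenerates along a foliation follows Dimitrov--Gao--Habegger \cite{DGH}, and Theorem \ref{intro height} is an analogue of Habegger's bounded height theorem \cite{Habegger}. Yuan and Zhang \cite{YZ} split CM heights according to embeddings of the field. Fit\'e and Goodman \cite{FG} used the determinant to attach a CM elliptic curve to an abelian threefold with imaginary multiplication. The passage from heights to Galois orbits is that of Daw--Orr \cite{DO1}, and the deduction of Theorem \ref{intro ZP} in $\S$\ref{ZP} follows the Pila--Zannier strategy as developed in \cite{HP16, DR}.

The simplest case already has a concrete meaning.

\begin{cor}\label{intro curves}
Let $Y$ be a Hodge generic curve in a moduli space of polarized abelian varieties of dimension $n + 1 \geq 3$ with multiplication of signature $(n,1)$ by an imaginary quadratic field. Only finitely many points of $Y$ correspond to abelian varieties that have a CM abelian subvariety of dimension at least two.
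\end{cor}

We rely on the hermitian form being definite in the directions normal to a special subvariety. This fails in higher rank, which leaves the following.

\begin{qtn}
Does Theorem \ref{intro height} hold for arithmetic lattices in $\SU(p,q)$ with $p > q \geq 2$?
\end{qtn}


\section{Preliminaries}\label{prelims}

Throughout, $\Qb \subset \C$. The letter $C$ denotes a positive constant that may change from line to line. Constants, including those implied by $\ll$, depend only on the dimensions of the abelian varieties involved, on $\ep$ where it appears, and on $X$ and $Y$ once these are fixed.

\subsection{Complex hyperbolic geometry}\label{geometry}

Give $\C^{n+1}$ a hermitian form $\langle\ ,\ \rangle$ of signature $(n,1)$. The ball $\Om \subset \PP^n$ is the set of negative lines, and we write $L_z$ for the line corresponding to $z$. A subspace $U$ containing a negative line determines a \emph{subball} $\Om_U = \Om \cap \PP(U)$. The subballs are exactly the complete connected totally geodesic complex submanifolds of $\Om$.

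The holomorphic bundle $\C^{n+1}/L_z$ gets a metric from its identification with $L_z^\perp$. Let $\widetilde P_c \to \Om$ be its Grassmann bundle of $c$-dimensional subspaces, and write points of $\widetilde P_c$ as pairs $(z,W)$ with $W \subseteq L_z^\perp$. The map $f(z,W) = W$ is a real analytic submersion onto the space of positive $c$-dimensional subspaces of $\C^{n+1}$. It need not be holomorphic, but its fibers $\Om_{W^\perp} \times \{W\}$ are closed complex submanifolds. We call them \emph{leaves}.

\begin{lem}\label{curvature}
The curvature form $\omega$ of the line bundle $(\det W)^{-1}$ on $\widetilde P_c$ is semipositive. Let $T \subseteq \widetilde P_c$ be a closed analytic set of pure dimension whose intersection with some leaf has an isolated point. Then $\omega|_T$ is positive definite at some smooth point of $T$.
\end{lem}

\begin{proof}
Since $\mathrm U(n,1)$ is transitive on $\widetilde P_c$, we can compute $\omega$ at one point. Take an orthonormal basis $e_0, \dots, e_n$ with $e_0$ negative. Write $L_z = \C(e_0 + z)$ with $z = (z',z'') \in \C^c \times \C^{n-c}$. The class of $u \in \C^n$ in $\C^{n+1}/L_z$ has squared norm
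\[
|u|^2 + \frac{|\langle u,z\rangle|^2}{1 - |z|^2}.
\]
Near $z = 0$ and $W = \C^c$, a subspace is spanned modulo $L_z$ by the columns of a matrix $\binom{1}{a}$, and $(z,a)$ are holomorphic coordinates. Let $s$ be the wedge of these columns and $\mathrm{pr}$ the orthogonal projection of $\C^n$ onto their span. Then
\[
\log \|s\|^2 = \log\det(1 + {}^t\conj a\, a) + \log\left(1 + \frac{|\mathrm{pr}(z)|^2}{1 - |z|^2}\right) = |a|^2 + |z'|^2 + O\big(|(z,a)|^3\big).
\]
Thus $\omega \geq 0$, and its kernel at the origin is the tangent space to the leaf $\{a = 0,\ z' = 0\}$. So $\ker\omega = \ker df$ everywhere.

Let $p$ be isolated in the intersection of $T$ with its leaf. Choose a coordinate ball $\mf B$ about $p$ whose closure contains no other point of that intersection. The compact set $f(T \cap \partial\mf B)$ misses $f(p)$. Hence the leaf through any $q \in T$ near $p$ meets $T \cap \mf B$ in a compact analytic subset of $\mf B$, which is finite. Choose a smooth point $q$ near $p$ around which $f|_T$ has constant rank. The fibers there are finite, so $df$ is injective on the tangent space of $T$ at $q$.
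\end{proof}

\subsection{Heights of abelian varieties}\label{height facts}

Let $(A,\lam)$ be a polarized abelian variety over $\Qb$ and $W \subseteq \Lie(A)$ a subspace. Choose a number field $K$ over which these are defined and $A$ is semistable. The N\'eron model gives an $\mc O_K$-lattice in $\Lie(A)$, and $\lam$ gives a hermitian metric at each embedding $K \to \C$. Give $W$ the induced lattice and metrics, and set
\[
\hgt(W) = -\frac{\widehat{\deg}\, W}{[K:\Q]}.
\]
This does not depend on $K$. Hadamard's inequality gives
\begin{equation}\label{subadditive}
\hgt(W_1 \oplus W_2) \leq \hgt(W_1) + \hgt(W_2).
\end{equation}
If $A' \to A$ has finite kernel and $A'$ has the pulled-back polarization, then $\Lie(A') \to \Lie(A)$ is integral and isometric, so it does not increase $\hgt$.

Let $h_F$ be the stable Faltings height and $h(A) = \max\{1, h_F(A)\}$. Then $\hgt(\Lie A) = h_F(A) + O(1 + \log\deg\lam)$. For $b \in \End(A)$, let $b^\dagger$ be the Rosati adjoint and put $\|b\|^2 = \Tr(b b^\dagger \mid H_1(A,\Q))$. We need four known estimates, in which $(A,\lam)$ is defined over a field of degree $d$.

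\begin{itemize}
\item[(H1)] (Bost; see \cite[$\S$4]{Gaudron}.) The maximal slope of $\Lie(A)^\vee$ is at most $C(h(A) + \log\deg\lam)$. Consequently $\hgt(W) \geq -C(h(A) + \log\deg\lam)$ for every $W$.

\item[(H2)] (Masser--W\"ustholz \cite{MW}; see p.~650 there for the dependence on $d$.) The discriminant of $\End(A_{\Qb})$ for the form $\|\cdot\|^2$ is $\ll (d\,h(A) \deg\lam)^C$.

\item[(H3)] (Masser's matrix lemma; see \cite{GR}.) At every complex embedding, the length $\rho$ of the shortest nonzero period satisfies $\rho^{-2} \ll d\,(h(A) + \log\deg\lam)$.

\item[(H4)] (Tsimerman \cite[$\S$3]{Tsimerman}, using \cite{AGHM, YZ} and Brauer--Siegel.) If $B$ has complex multiplication by $\mc O_k$, where $k$ is a CM field of degree $2\dim B$, then $h(B) \ll |\mathrm{disc}\, k|^\ep$.
\end{itemize}

\subsection{Hodge classes and integral structures}

\begin{lem}\label{integral}
Let $A$ and $B$ be abelian varieties over $\Qb$ with good reduction everywhere, and let $\phi : H_m(B(\C),\Z) \to H_m(A(\C),\Z)$ be a morphism of Hodge structures. For a large enough number field $K$, the map $\phi \otimes \C$ descends to a $K$-linear map $\phi_\dR : H_m^\dR(B) \to H_m^\dR(A)$ with the following properties.
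\begin{enumerate}
\item At each embedding $K \to \C$, it comes from a morphism of rational Hodge structures.
\item It respects the lattices given by the abelian schemes over $\mc O_K$.
\end{enumerate}
\end{lem}

\begin{proof}
Hodge classes on abelian varieties are absolute Hodge \cite{Deligne1}. This gives $\phi_\dR$, property (1), and the Galois equivariance of every $\phi \otimes \Z_p$. By Blasius \cite{Blasius}, $\phi \otimes \Q_p$ and $\phi_\dR$ correspond under the de Rham comparison isomorphism at every place above $p$. For smooth proper models with torsion-free de Rham cohomology, such as abelian schemes, the de Rham lattice is obtained from the \'etale lattice by a functor defined on all lattices in de Rham representations. See \cite{BMS} and \cite[$\S$8]{CK}. Since $\phi \otimes \Z_p$ respects the \'etale lattices, (2) follows.
\end{proof}


\section{Arithmetic ball quotients}\label{arithmetic}

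\subsection{Arithmetic lattices and abelian schemes}\label{schemes}

Assume $n \geq 2$. Let $E$ be a CM field and $D$ a central simple $E$-algebra of degree $n+1$ with an involution $*$ of the second kind. Suppose that for one embedding $\sigma : E \to \C$ we have $D \otimes_{E,\sigma} \C = \End(\C^{n+1})$, with $*$ the adjoint for $\langle\ ,\ \rangle$, and that at the other infinite places $*$ is the adjoint for a definite form. Fix an order $\Lambda \subset D$. Up to conjugacy and commensurability, every arithmetic lattice in $\PU(n,1)$ is the image of $\SU(D,*) \cap \Lambda$ for some such data \cite{PR}. Until $\S$\ref{final}, $\Gam$ is a neat principal congruence subgroup of this group, of level at least $3$, and $\pi : \Om \to X = \Gam\backslash\Om$ is the projection.

Choose a CM type containing $\sigma$, so that $D_\R = D \otimes \R$ is a product of complex matrix algebras. For $z \in \Om$, let $J_z \in D_\R$ act as $-i$ on $L_z$ and as $i$ on $L_z^\perp$ in the factor at $\sigma$, and be the scalar $i$ in the other factors. Left multiplication by $J_z$ makes $A_z = D_\R/\Lambda$ a complex torus, on which $\Lambda$ acts by right multiplication. Fix $o \in \Om$ and take $\beta \in D$ with $\beta^* = -\beta$ close to $-J_o$. A positive multiple of
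\[
\psi(u,v) = \Tr_{D/\Q}(\beta u^* v)
\]
then polarizes every $A_z$. We obtain a polarized abelian scheme over $X$ with an action of $\Lambda$. All of this is defined over a number field $K_0$, which we take to contain the normal closure of $E$. Special subvarieties are defined over $\Qb$.

The subspace of $\Lie(A_z)$ on which $E$ acts through $\sigma$ is
\begin{equation}\label{Lie sigma}
\Lie(A_z)_\sigma = \Hom(\C^{n+1}, \C^{n+1}/L_z) \cong \Hom(\C^{n+1}, L_z^\perp).
\end{equation}
The first identification is holomorphic in $z$. The metric is the tensor product of $\langle\ ,\ \rangle$ on $L_z^\perp$ with a fixed metric on the other factor. The $\Lambda$-stable subspaces of \eqref{Lie sigma} are those of the form $\Hom(\C^{n+1},W)$.

\subsection{Special subvarieties}

Let $R_z$ be the centralizer of $\Lambda$ in $\End(A_z) \otimes \Q$. Equivalently, $R_z$ is the centralizer of $J_z$ in $D$, acting on the left. The Rosati involution restricts to $*$ on $R_z$. The center $k_z$ of $R_z$ contains $E$, so it is a product of CM fields on which $*$ is complex conjugation. It preserves $L_z$. Let $U_z \subseteq \C^{n+1}$ be the eigenspace of $k_z$ that contains $L_z$, and put
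\[
N_z = \Hom(\C^{n+1}, U_z^\perp) \subseteq \Lie(A_z).
\]

\begin{lem}\label{special closure}
The smallest special subvariety containing $\pi(z)$ is $\pi(\Om_{U_z})$. Moreover, $N_z$ is the sum of the eigenspaces $\Lie(A_z)_\tau$ over the characters $\tau : k_z \to \C$ that extend $\sigma$ and satisfy $\Lie(A_z)_{\conj\tau} = 0$.
\end{lem}

\begin{proof}
Let $M$ be the Mumford--Tate group of $A_z$. It acts by left multiplications. The smallest special subvariety containing $\pi(z)$ is the image of $M(\R)^+z$. This orbit is a totally geodesic complex submanifold, hence a subball $\Om_U$, and $U$ is $M$-stable.

The $E$-span $R'$ of $M(\Q)$ in $D$ is a semisimple algebra with centralizer $R_z$, so its center is $k_z$. Therefore $U_z$ is an isotypic component for $R' \otimes_{E,\sigma} \C$. Since $J_z \in R' \otimes \R$, this algebra contains the rank one projector onto $L_z$, and so $U_z$ is irreducible. As $M$ commutes with $k_z$, we have $0 \neq U \subseteq U_z$. Thus $U = U_z$.

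The eigenspaces of $k_z$ in $\C^{n+1}$ are mutually orthogonal, so $U_z^\perp$ is the sum of those other than $U_z$. For $\tau$ extending $\sigma$, we have $\Lie(A_z)_{\conj\tau} = 0$ exactly when $J_z$ acts as $i$ on the $\tau$-eigenspace, that is, when this eigenspace is not $U_z$.
\end{proof}

For $x = \pi(z)$ we also write $A_x$, $R_x$, $k_x$, and $N_x$. By the lemma, the codimension of $\spc(x)$ is $c(x) = \dim N_x/(n+1)$. If $x$ is algebraic, the second assertion shows that $N_x$ is defined over $\Qb$ and that $c(x)$ is invariant under $\mathrm{Gal}(\Qb/K_0)$.

Call a subspace \emph{special} if it is $U_z$ for some $z$. There are countably many, since each is an eigenspace of an element of $D$. A weakly special subdomain of $\Om$ is by definition a factor $\Om_1 \times \{\mathrm{pt}\}$ of a special subdomain $\Om_1 \times \Om_2$. Subballs are irreducible, so weakly special subdomains of positive dimension are special.


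\section{Heights of isolated intersections}\label{heights}

\subsection{Determinants of lattices}

We first bound $\hgt(N_x)$ from above. The point of the next result is that the height of $A$ does not appear in it.

\begin{prop}\label{determinant}
Let $k$ be a CM field and $\Delta = |\mathrm{disc}\, k|$. Let $(A,\lam)$ be a polarized abelian variety over $\Qb$ with an action of $\mc O_k$, on which the Rosati involution is complex conjugation. If $\tau : k \to \Qb$ satisfies $\Lie(A)_{\conj\tau} = 0$, then
\[
\hgt(\Lie(A)_\tau) \leq C(\Delta^\ep + \log\deg\lam).
\]
\end{prop}

\begin{proof}
Let $r$ be the rank of $H_1(A,\Z)$ over $\mc O_k$, and put $m_\rho = \dim\Lie(A)_\rho$ for each embedding $\rho$ of $k$. Then $m_\rho + m_{\conj\rho} = r$ and $m_\tau = r$. We work over a sufficiently large number field $K$. If $\{w_i\}$ is a basis of $\mc O_k$ and $\{w_i^\vee\}$ the dual basis for the trace form, then the idempotent of $k \otimes K$ attached to $\rho$ is $\sum w_i \otimes \rho(w_i^\vee)$. It becomes integral after multiplication by $\Delta$.

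The variety $A$ has good reduction everywhere. Indeed, let $T$ be the toric part of the Raynaud extension at a finite place. Its character group is an $\mc O_k$-module, so $\Lie(T)$ is free over $k \otimes K_v$. It is a subspace of $\Lie(A) \otimes K_v$, in which $\conj\tau$ does not occur. Hence $T$ is trivial.

\medskip\noindent\emph{Step 1: a CM variety with the same ideal class.}
By Steinitz's theorem,
\[
H_1(A,\Z) \cong \mf a_1 \oplus \cdots \oplus \mf a_r,
\]
where $\mf a_j = \mc O_k$ for $j > 1$ and $\mf a_1$ is any ideal in the class of the determinant of this lattice. Take $\mf a_1$ integral of norm $\ll \Delta^{1/2}$. Choose CM types $\Phi_1, \dots, \Phi_r$ so that each $\rho$ lies in exactly $m_\rho$ of them. Put $B_j = \C^{\Phi_j}/\mf a_j$ and $B = \prod B_j$, and fix an $\mc O_k$-isomorphism $\iota : H_1(B,\Z) \to H_1(A,\Z)$.

By Minkowski's second theorem, every point of $k \otimes \R$ is within $O(\Delta^{1/2})$ of $\mc O_k$. So there is a totally imaginary $\xi_j \in \mc O_k$, all of whose conjugates are $O(\Delta^{1/2})$, with any prescribed signs of imaginary parts on $\Phi_j$. For the right signs, $\Tr(\xi_j u \conj v)$ polarizes $B_j$ with degree $\ll \Delta^C$. Give $B$ the product polarization $\lam_B$.

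The eigenlines in $\Lie(B_j)$ are orthogonal, and the sum of their lattices contains $\Delta$ times the full lattice. Therefore
\[
\sum_{\rho \in \Phi_j} \hgt(\Lie(B_j)_\rho) \leq \hgt(\Lie B_j) + C\log\Delta.
\]
By (H4) and (H1), the right side is at most $C\Delta^\ep$ and each term on the left is at least $-C\Delta^\ep$. So each term is at most $C\Delta^\ep$, and \eqref{subadditive} gives
\begin{equation}\label{CM bound}
\hgt(\Lie(B)_\tau) \leq C\Delta^\ep.
\end{equation}

\noindent\emph{Step 2: finite places.}
The map $\iota$ need not respect Hodge structures, but its determinant does. Let $e \in k^{\otimes r}$ be the idempotent attached to the multiplication map $k^{\otimes r} \to k$. Let $p$ be the composition of $e$ with the projector onto alternating tensors in $H_1(B,\Q)^{\otimes r}$. Over $\C$, its image is the sum of the lines $\det H_1(B,\C)_\rho$. The line indexed by $\rho$ has Hodge type $(-m_\rho,-m_{\conj\rho})$, as does the corresponding line for $A$. Hence
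\[
\phi = \iota^{\otimes r} \circ p : H_1(B,\Q)^{\otimes r} \to H_1(A,\Q)^{\otimes r}
\]
is a morphism of Hodge structures. The idempotent $e$ is a product of $r-1$ elements of the form $\sum w_i \otimes w_i^\vee$, so $r!\,\Delta^r\phi$ is integral. Apply Lemma \ref{integral} to this multiple, viewed as a map between K\"unneth summands of $H_r(B^r)$ and $H_r(A^r)$.

Since $m_\tau = r$, the surjection $H_1^\dR \to \Lie$ is an isomorphism on $\tau$-eigenspaces, for both $A$ and $B$. So $\phi_\dR$ induces an isomorphism
\[
\phi_\tau : \det\Lie(B)_\tau \to \det\Lie(A)_\tau.
\]
The map $H_1^\dR \to \Lie$ is also surjective on lattices. Thus $\Delta$ times an integral vector of $\Lie(B)_\tau$ lifts to an integral vector of $H_1^\dR(B)_\tau$. It follows that $r!\,\Delta^{2r}\phi_\tau$ is integral.

\medskip\noindent\emph{Step 3: infinite places.}
Let $\psi_A$ and $\psi_B$ be the Riemann forms, and write $\psi_A(\iota u,\iota v) = \psi_B(gu,v)$. Then $g$ is $k$-linear, and $\alpha = \det_k g$ satisfies
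\[
|\mathrm N_{k/\Q}(\alpha)| = |{\det}_\Q\, g| = \deg\lam/\deg\lam_B \leq \deg\lam.
\]
Each polarization gives a pairing $(\ ,\ )$ between $\det(H_1^\dR)_\tau$ and $\det(H_1^\dR)_{\conj\tau}$, defined over $K$. By construction,
\[
(\phi_\dR s, \phi_\dR t)_A = \tau(\alpha)\,(s,t)_B.
\]
This is an identity over $K$, so it holds at every embedding $v : K \to \C$. There, $\|s\|_v^2$ is a universal constant times $|(s,\conj s)|_v$, where the bar is conjugation for the Betti structure at $v$. By Lemma \ref{integral}(1), $\phi_\dR$ commutes with this conjugation. Therefore $\|\phi_\tau s\|_v^2 = |\tau(\alpha)|_v\,\|s\|_v^2$. Averaging over $v$ and using Step 2, we get
\[
\hgt(\Lie(A)_\tau) \leq \hgt(\Lie(B)_\tau) + \log(r!\,\Delta^{2r}) + \frac{\log|\mathrm N_{k/\Q}(\alpha)|}{2[k:\Q]}.
\]
With \eqref{CM bound}, this proves the proposition.
\end{proof}

\begin{cor}\label{upper}
Let $x \in X(\Qb)$, and suppose $b \in \End(A_x)$ satisfies $k_x = \Q[b]$. Then $\hgt(N_x) \leq C\|b\|^\ep$.
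\end{cor}

\begin{proof}
Write $k_x = \prod k_i$ and $\mc O = \prod \mc O_{k_i}$. The eigenvalues of $b$ have absolute value at most $\|b\|$, so $|\mathrm{disc}\,\Z[b]| \ll \|b\|^C$. The same bound holds for $m = [\mc O : \Z[b]]$ and for the discriminant of each $k_i$. The sublattice $m\mc O_{k_i} H_1(A_x,\Z)$ defines an abelian variety $A_i$ with an action of $\mc O_{k_i}$. These sublattices are mutually orthogonal, and their sum contains $mH_1(A_x,\Z)$. Thus $\prod A_i \to A_x$ is an isogeny, and the pulled-back polarization of each $A_i$ has degree $\ll m^C$.

By Lemma \ref{special closure}, $N_x$ is the direct sum of the images of certain eigenspaces $\Lie(A_i)_\tau$ with $\Lie(A_i)_{\conj\tau} = 0$. Now apply Proposition \ref{determinant} and \eqref{subadditive}.
\end{proof}

\subsection{The normal space at an isolated point}

Fix a subvariety $Y \subseteq X$ defined over $\Qb$. Say that $x = \pi(z) \in Y(\Qb)$ is \emph{isolated} if $z$ is an isolated point of $\Om_{U_z} \cap \pi^{-1}(Y)$. By Lemma \ref{special closure}, an isolated point of $Y \cap S$, for $S$ special, is isolated in this sense.

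\begin{prop}\label{lower}
Every isolated point $x$ satisfies $h(A_x) \ll \max\{1, \hgt(N_x)\}$.
\end{prop}

\begin{proof}
We may fix $c = c(x)$. Let $P \to X$ be the variety over $\Qb$ that parametrizes pairs $(x,N)$, where $N$ is a $\Lambda$-stable subspace of $\Lie(A_x)_\sigma$ of dimension $c(n+1)$. By \eqref{Lie sigma}, $P(\C) = \Gam\backslash\widetilde P_c$, and the line bundle $\mc M = (\det N)^{-1}$ has curvature $(n+1)\omega$.

Let $T \subseteq P$ be a subvariety over $\Qb$ that lies over $Y$ and contains $(x,N_x)$ for some isolated $x$. We will show that
\begin{equation}\label{generic}
h(A_y) \ll_T \max\{1,\hgt(N)\}
\end{equation}
for all algebraic points $(y,N)$ in a dense Zariski open subset of $T$. The proposition follows by Noetherian induction, starting from the components of $P|_Y$ and discarding those that contain no such pair $(x,N_x)$. We may assume $\dim T > 0$.

The leaf through $(z,U_z^\perp)$ is $\Om_{U_z} \times \{U_z^\perp\}$. Since $x$ is isolated, Lemma \ref{curvature} applies to the preimage of $T$ in $\widetilde P_c$. Thus the curvature of $\mc M|_T$ is positive definite at some smooth point.

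We next choose a model. By Gabber's lemma \cite[1.6]{Deligne2} and resolution of singularities, there are
\begin{itemize}
\item a flat projective scheme $\mc T$ over a ring of integers, with smooth geometrically connected generic fiber $T'$,
\item a normal crossings divisor $\partial \subset T'$ and a dominant generically finite map $T' \ssm \partial \to T$, and
\item a semiabelian scheme $\mc G \to \mc T$ extending the pullback of our abelian scheme.
\end{itemize}
By first passing to the closure of a graph in a Grassmann bundle, we can arrange that $N$ extends to a subbundle of $\Lie(\mc G)$. Then $\mc M$ extends to $\mc T$. At each complex embedding, the metric on $\Lie(\mc G)$ has logarithmic singularities \cite{Mumford}, \cite[Ch.~V]{FC}. That is, if $t = 0$ is a local equation for $\partial$, it is within a factor $O(|\log|t||^C)$ of a smooth metric.

We claim that $\mc M$ is big on $T'$. A local weight $\varphi$ of its metric is plurisubharmonic off $\partial$ and is $O(\log|\log|t||)$. For $\eta > 0$, the function $\varphi + \eta\log|t|$ tends to $-\infty$ along $\partial$, so it extends plurisubharmonically. Apply the maximum principle on a polydisc whose distinguished boundary misses $\partial$, and let $\eta \to 0$. We see that $\varphi$ is locally bounded above, so it too extends. Hence $c_1(\mc M)$ contains a closed positive current that is smooth off $\partial$ and positive definite somewhere. By Boucksom \cite{Boucksom}, the volume of $\mc M$ is at least the integral of the top power of the absolutely continuous part of this current. This proves the claim.

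Let $h_{\mc M}$ be a Weil height for $\mc M$, and let $h_0 \geq 1$ be one for an ample bundle on $T'$. By Kodaira's lemma, $h_0 \leq Ch_{\mc M} + C$ on a dense open set. A point $y' \in (T' \ssm \partial)(K)$ over $(y,N)$ extends to an $\mc O_K$-point of $\mc T$, along which $\mc G$ pulls back to the connected N\'eron model of $A_y$. So $\hgt(N)$ is the height of $y'$ for $\mc M$ with its singular metrics. The average of the archimedean local heights of $y'$ relative to $\partial$ is $O(h_0(y'))$. By concavity of the logarithm,
\[
|\hgt(N) - h_{\mc M}(y')| \ll 1 + \log h_0(y').
\]
Thus $h_0(y') \ll \max\{1,\hgt(N)\}$ on a dense open set. The same comparison for $\det\Lie(\mc G)$ gives $h(A_y) \ll h_0(y')$, and \eqref{generic} follows.
\end{proof}

\subsection{Proof of the height bound}

Combining the two bounds gives our main technical result, which contains Theorem \ref{intro height}.

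\begin{thm}\label{main bound}
Let $x \in Y(\Qb)$ be isolated and $d = [K_0(x):\Q]$. Then $h(A_x) \ll d^\ep$. Moreover, there is $b \in \End(A_x)$ with $k_x = \Q[b]$ and $\|b\| \ll d^C$.
\end{thm}

\begin{proof}
Write $h = h(A_x)$, and call a quantity \emph{small} if it is $\ll (dh)^C$. The inner product $[\ ,\ ]$ attached to $\|\cdot\|$ takes rational values with bounded denominators on $\End(A_x)$. By (H2) and Minkowski's second theorem, $\End(A_x)$ has a basis $\{b_j\}$ of small norm.

Let $\{a_i\}$ be a fixed basis of $\Lambda$, acting on the right. The norms $\|a_i\|$ do not depend on $x$. The algebra $R_x$ is cut out by the linear equations $[ba_i - a_ib,\, b_j] = 0$ in $b$. Their coefficients are small, since $\|\cdot\|$ is submultiplicative. By Cramer's rule, $R_x$ is spanned by endomorphisms of small norm. Repeating the argument with these added to the $a_i$ shows the same for $k_x$. Some combination $b$ of the resulting elements, with bounded integer coefficients, separates the characters of $k_x$. Then $k_x = \Q[b]$ and $\|b\| \ll (dh)^C$.

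By Proposition \ref{lower} and Corollary \ref{upper},
\[
h \ll \|b\|^\ep \ll (dh)^{C\ep},
\]
where the constant in the exponent does not depend on $\ep$. Taking $\ep$ small gives both assertions.
\end{proof}


\section{Unlikely intersections}\label{ZP}

Definable means definable in $\R_{\mathrm{an},\exp}$. Fix an open semialgebraic set $\mc F \subset \Om$ with $\pi(\mc F) = X$, which is relatively compact if $X$ is compact and is a finite union of Siegel sets otherwise. Then $\pi|_{\mc F}$ is definable \cite{KUY}.

\subsection{Anomalous points}

In this subsection $Y \subseteq X$ is any subvariety over $\C$. For $z \in \pi^{-1}(Y)$ and a subspace $U \supseteq L_z$, put
\[
a(z,U) = \dim_z\big(\Om_U \cap \pi^{-1}(Y)\big), \qquad \delta(z,U) = \dim\Om_U - a(z,U).
\]
Call $\pi(z)$ \emph{anomalous} if $a(z,U) > 0$ and $\delta(z,U) < n - \dim Y$ for some $U$. The next two lemmas are versions for the ball of results in \cite{HP16, DR}.

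\begin{lem}\label{AS}
Let $Z \subseteq \pi^{-1}(Y)$ be an irreducible, locally closed analytic set of positive dimension, contained in an algebraic set $Q \subseteq \PP^n$. There is a special subspace $U$ with $Z \subseteq \Om_U$ and $\delta(z,U) \leq \dim Q - \dim Z$ for all $z \in Z$.
\end{lem}

\begin{proof}
Let $\Om_U$ be a minimal weakly special subdomain containing $Z$. It has positive dimension, so it is special. Let $X_U$ be its quotient by its stabilizer in $\Gam$. Let $Q'$ be the Zariski closure of $Z$ in $\PP(U)$, and $Y'$ the Zariski closure of the image of $Z$ in $X_U$. That image lies in no proper weakly special subvariety of $X_U$. The Ax--Schanuel theorem \cite[Theorem 1.1]{MPT}, applied to $Q' \times Y'$, therefore gives
\[
\dim Q' + \dim Y' \geq \dim Z + \dim X_U.
\]
Since $Y'$ maps into $Y$, we have $a(z,U) \geq \dim Y'$ for all $z \in Z$.
\end{proof}

\begin{lem}\label{anomalous}
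The anomalous points of $Y$ lie in a finite union of proper special subvarieties of $X$.
\end{lem}

\begin{proof}
Let $z \in \mc F$ lift an anomalous point. Among the subspaces $U$ with $a(z,U) > 0$, consider those that minimize $\delta(z,U)$, and among these the ones of largest dimension. Let $\mc U$ be the set of subspaces that arise in this way as $z$ varies. It is definable. It does not contain $\C^{n+1}$, because $\delta(z,\C^{n+1}) = n - \dim Y$.

Let $U \in \mc U$ arise from $z$, and let $Z$ be a local component of $\Om_U \cap \pi^{-1}(Y)$ at $z$ of dimension $a(z,U)$. Then $Z$ spans $U$, for otherwise its span would have smaller $\delta$. Lemma \ref{AS}, with $Q = \PP(U)$, gives a special subspace $U' \supseteq U$ with $\delta(z,U') \leq \delta(z,U)$. By maximality $U' = U$. So $\mc U$ consists of special subspaces. Being countable and definable, it is finite.
\end{proof}

\subsection{Counting conjugates}

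We use the following form of the Pila--Wilkie theorem \cite[Corollary 7.2]{HP16}. Let $\mc Z \subseteq \R^l \times \R^m$ be definable and $\ep > 0$. There is a constant $C$ with the following property. Suppose that, for some $H \geq 1$, the points $(b,z) \in \mc Z$ with $b$ rational of height at most $H$ have more than $CH^\ep$ distinct second coordinates. Then $\mc Z$ contains a continuous definable path $(b(t),z(t))$ with $b(t)$ semialgebraic and $z(t)$ nonconstant.

\begin{prop}\label{counting}
Let $Y \subseteq X$ be defined over $\Qb$. The points $x \in Y$ with $c(x) > \dim Y$ lie in a finite union of proper special subvarieties of $X$.
\end{prop}

\begin{proof}
Let $Y_0$ be the intersection of $Y$ with the finite union in Lemma \ref{anomalous}. Enlarge $K_0$ so that $Y$ and $Y_0$ are defined over it. Fix $c > \dim Y$. It suffices to prove that
\[
\Sigma = \{x \in Y \ssm Y_0\ :\ c(x) = c\}
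\]
is finite. If $x \in \Sigma$, then no branch of $\spc(x)$ at $x$ meets $Y$ in positive dimension there, since $x$ is not anomalous. So $x$ is an isolated point of $Y \cap \spc(x)$, and in particular it is algebraic. The set $\Sigma$ is stable under $\mathrm{Gal}(\Qb/K_0)$.

Let $x = \pi(z) \in \Sigma$ with $z \in \mc F$, and put $d = [K_0(x):\Q]$. The endomorphism $b$ of Theorem \ref{main bound} is left multiplication by an element of $\Lambda$, and $U_z$ is an eigenspace of $b$. We claim that the coordinates of $b$ in a fixed basis of $\Lambda$ are $\ll d^C$.

Let $|\cdot|_z$ be the norm on $D_\R$ given by the polarization of $A_z$. If $X$ is compact, these norms are uniformly equivalent for $z \in \mc F$, and the claim is clear. Otherwise, the description of a Siegel set shows that $|u|_z$ is uniformly comparable to $|g_t^{-1}\gamma^{-1}u|_o$. Here $\gamma$ is one of finitely many rational elements, $t \gg 1$, and $g_t$ lies in a $\Q$-split torus, acting on rational subspaces of $D$ with the weights $t^{-1}$, $1$, $t$. Thus $|\cdot|_z$ and $|\cdot|_o$ differ by a factor $O(t)$, and $\Lambda$ has a nonzero vector with $|u|_z \ll t^{-1}$. By (H3), $t^2 \ll d\,h(A_x)$. Therefore
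\[
|b|_o \ll t\,|b \cdot 1|_z \ll t^2\|b\| \ll d^C,
\]
as claimed.

In particular, the points of $\Sigma$ of bounded degree lie on finitely many special subvarieties of codimension $c$, as isolated points of their intersections with $Y$. So there are finitely many of them. Suppose then that $d$ is unbounded on $\Sigma$.

Let $\mc Z$ be the definable set of $(b,z) \in D_\R \times \mc F$ such that $\pi(z) \in Y \ssm Y_0$ and $L_z$ lies in an eigenspace of $b$ of codimension $c$ in $\C^{n+1}$. The conjugates of $x$ give $\gg d$ points of $\mc Z$, with distinct $z$ and with $b$ rational of height $\ll d^C$. For large $d$ we obtain a path $(b(t),z(t))$ in $\mc Z$ as above. Restrict it to an interval on which it is real analytic and $z(t)$ is nonconstant.

The eigenvalue of $b(t)$ on $L_{z(t)}$ is a continuous root of the characteristic polynomial of $b(t)$, so it is semialgebraic in $t$. The corresponding eigenspaces therefore lie on a complex algebraic curve in the Grassmannian. The union $Q \subseteq \PP^n$ of the projective subspaces parametrized by this curve has dimension at most $n - c + 1$. The analytic set $Q \cap \pi^{-1}(Y)$ contains the arc $z(t)$, so it has a local component $Z$ of positive dimension through some $z(t_0)$. Lemma \ref{AS} gives a subspace $U$ with $a(z(t_0),U) > 0$ and
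\[
\delta(z(t_0),U) \leq n - c < n - \dim Y.
\]
So $\pi(z(t_0))$ is anomalous. This is a contradiction, since it is not in $Y_0$.
\end{proof}

\subsection{Proof of the main result}\label{final}

We first remove the hypothesis on the field of definition, by an argument in the style of \cite{BMZ, BD}.

\begin{prop}\label{nondense}
Let $Y \subseteq X$ be Hodge generic. The union of the subvarieties $V \subseteq Y$ with $\dfc(V) < \dfc(Y)$ is not Zariski dense in $Y$.
\end{prop}

\begin{proof}
We have $\dfc(Y) = n - \dim Y$. If such a $V$ has positive dimension, its points are anomalous, and Lemma \ref{anomalous} applies. Otherwise $V$ is a point $x$ with $c(x) > \dim Y$. If $Y$ is defined over $\Qb$, Proposition \ref{counting} applies.

If it is not, choose algebraically closed fields $K \subset K' \subseteq \C$, with $K'/K$ of transcendence degree one, so that $Y$ is defined over $K'$ but not over $K$. The smallest subvariety $Y^+$ over $K$ that contains $Y$ has dimension $\dim Y + 1$. The Zariski closure of $Y \cap X(K)$ is defined over $K$, so it is a proper subset of $Y$. It remains to consider $x \notin X(K)$. The smallest subvariety over $K$ containing $x$ then has positive dimension and lies in $Y^+ \cap \spc(x)$. Since
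\[
\dim\spc(x) - 1 \leq n - \dim Y - 2 < n - \dim Y^+,
\]
the point $x$ is anomalous for $Y^+$. By Lemma \ref{anomalous}, all such points lie in finitely many proper special subvarieties, and none of these contains $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro ZP}]
Now let $\Gam$ be any arithmetic lattice. We argue by induction on $\dim Y$. If $\dim\spc(Y) \leq 1$, then $Y$ is a point or is special, and it is its only optimal subvariety.

Otherwise, there is a ball quotient $X'$ as in $\S$\ref{schemes} and a finite surjective morphism of connected Shimura varieties $X' \to \spc(Y)$. Images of special subvarieties under this map are special, as are components of their preimages. Hence it preserves defects. Choose a subvariety $Y' \subseteq X'$ that maps onto $Y$. It is Hodge generic in $X'$.

An optimal subvariety $V \subsetneq Y$ has $\dfc(V) < \dfc(Y)$, and it is the image of a subvariety of $Y'$ with the same defect. By Proposition \ref{nondense}, all such $V$ lie in one proper closed subset of $Y$. Each is optimal in some component of that subset, so there are finitely many by induction. The last assertion of the theorem follows, since the points in question have defect less than $\dfc(Y)$ and so lie in optimal subvarieties other than $Y$.
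\end{proof}

\begin{proof}[Proof of Corollary \ref{intro curves}]
Let $E$ be the field and $A$ an abelian variety as in the statement. Its largest CM abelian subvariety $A'$ is stable under $E$ up to isogeny. It gives an orthogonal decomposition $H_1(A,\Q) = V' \oplus V''$ of hermitian spaces over $E$, with $\dim_E V' = \dim A' \geq 2$. One of the two summands is positive definite. If $V'$ is, then the point lies on the special subvariety defined by $V''$, which has codimension $\dim A'$. If $V''$ is, then it corresponds to a power of a CM elliptic curve up to isogeny, so $A$ is CM and the point is special. In both cases the point lies on a special subvariety of codimension at least two, and Theorem \ref{intro ZP} applies.
\end{proof}


\end{document}
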